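\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\vr}{\varrho}
\newcommand{\de}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sF}{\mathsf F}
\newcommand{\odd}{\mathsf{odd}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Exceptional domains with knotted holes]{Exceptional subdomains of $\R^3$ with arbitrarily knotted holes}
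\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Overdetermined problems, exceptional domains, one-phase free boundary problem, electrostatic equilibrium, knots}

\begin{abstract}
A domain is exceptional if it carries a positive harmonic function with zero Dirichlet data and constant Neumann data. We prove that every link in $\R^3$ is formed by the holes of an exceptional domain with finitely many boundary components. In particular, the zero set of an entire classical solution of the one-phase Bernoulli problem can have a compact component of any knot type. The boundary is a union of thin tubes on which the constant charge distribution is in equilibrium. It is obtained by desingularizing the lines through the edges of a polygon, and no symmetry is imposed.
\end{abstract}

\maketitle

\textbf{MSC 2020}: 35N25, 35R35, 31B10, 35B25, 57K10

\section{Introduction and main result}

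A smooth domain $\Omega\subset\R^N$ is \emph{exceptional} if there is a function $u$ with
\begin{equation}\label{eq:main}
\Delta u=0,\quad u>0\quad\text{in }\Omega,\qquad\qquad u=0,\quad|\nabla u|=1\quad\text{on }\de\Omega .
\end{equation}
Extended by zero, $u$ is an entire classical solution of the one-phase free boundary problem of Alt and Caffarelli \cite{AC}. We call the bounded components of $\R^N\setminus\Omega$ the \emph{holes} of $\Omega$.

Hauswirth, H\'elein and Pacard \cite{HHP} asked for a description of all exceptional domains. In the plane, topology largely decides the question. After work of Khavinson, Lundberg and Teodorescu \cite{KLT}, Traizet \cite{Tr} showed that the only finitely connected examples are the half-plane, the exterior of a disk and the domain found in \cite{HHP}. Topological hypotheses also govern the local theory of Jerison and Kamburov \cite{JK}.

Much less is known in $\R^3$. A bounded connected complement must be a ball, by a theorem of Reichel \cite{Re}. Fall, Minlend and Weth \cite{FMW} found periodic surfaces of revolution which bifurcate from the cylinder; see \cite{MWW} for higher dimensions. Liu, Wang and Wei \cite{LWW} constructed an axially symmetric example of catenoid type, and Basulto and Kamburov \cite{BK} obtained periodic perturbations of the product of the domain in \cite{HHP} with a line. All these examples are axially symmetric or invariant under a translation. On the rigidity side, Fern\'andez-Real, Florit-Simon and Serra \cite{FFS} proved that every solution of finite Morse index in $\R^3$ is axially symmetric. They expect many more solutions of finite topology, in view of the homogeneous solutions of Hines, Kolesar and McGrath \cite{HKM}. The latter are singular at the origin, and their zero sets are cones.

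This leaves open how complicated an exceptional domain of finite topology can be. Our main result is that its holes can be knotted and linked in every possible way.

\begin{Theorem}\label{theo1}
Let $\cK\subset\R^3$ be a smooth link with finitely many components, and let $\mathcal U$ be a neighbourhood of $\cK$. There exist an exceptional domain $\Omega\subset\R^3$ with real analytic boundary and an integer $m$ with the following properties.
\begin{itemize}
\item[(i)] The holes of $\Omega$ are solid tori. Their union lies in $\mathcal U$ and is a tubular neighbourhood of a link isotopic to $\cK$.
\item[(ii)] $\R^3\setminus\Omega$ has exactly $m$ further components, each a solid tube with two ends.
\item[(iii)] The solution $u$ of \eqref{eq:main} satisfies $\max_{|x|\le R}u=(c+o(1))(\log R)^m$ as $R\to\infty$, for some $c>0$.
\end{itemize}
Moreover, the constant charge distribution on $\de\Omega$ is an electrostatic equilibrium: its normalized potential is constant on $\R^3\setminus\Omega$.
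\end{Theorem}

To our knowledge, no exceptional domain with a knotted boundary component was known before. Theorem \ref{theo1} shows that the finite connectivity theorem of \cite{Tr} has no three-dimensional counterpart with a finite list of isotopy types. It also shows that Reichel's theorem fails for an individual hole in the strongest sense, as soon as finitely many unbounded conductors are present.

The theorem follows from a more precise statement. We call a polygonal link $\cP$ \emph{generic} if
\begin{itemize}
\item[(P1)] all its exterior angles lie in $(0,\pi/2)$;
\item[(P2)] the lines through two different edges are not parallel, and they are disjoint unless the edges are adjacent;
\item[(P3)] for each component of $\cP$, the infinitesimal rotations about its edges span the Lie algebra of rigid motions of $\R^3$.
\end{itemize}

\begin{Theorem}\label{theo2}
There is an absolute constant $m_0$ such that the following holds. Let $\cP$ be a generic polygonal link with $m\ge m_0$ edges. Then for every small $\e>0$ there is an exceptional domain $\Omega_\e$ with the properties listed in Theorem \ref{theo1}, whose holes form a tubular neighbourhood of a link isotopic to $\cP$. As $\e\to0$, the union of the holes converges to $\cP$, and $\R^3\setminus\Omega_\e$ converges locally to the union of the $m$ lines through the edges of $\cP$, in the Hausdorff sense.
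\end{Theorem}

As in \cite{FMW}, we take $u$ to be minus the normalized potential of the unit charge density on a surface $\Sigma$, and we solve the equation $u=0$ on $\Sigma$. Here $\Sigma$ consists of tubes of radius about $\e$ around curves, which we call wires. There are three main points.

First, a closed charged wire tends to expand and has to be confined. To leading order, the curvature of a wire is the normal electric field divided by $\log(1/\e)$, so wires are almost straight. However, two wires which pass each other at a distance equal to a suitable power of $\e$ repel each other over about $\log(1/\e)$ dyadic scales. They are then deflected by a definite angle, which can be any number in $(0,\pi/2)$. We insert such a junction at every vertex of $\cP$. This reconnects the $m$ lines into a copy of $\cP$ and $m$ open wires, whose ends follow the gradient flow of the logarithmic energy on $S^2$.

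Second, the kernel which produces the bifurcation in \cite{FMW} is now a resonance. It creates a ripple along each tube, which has to be controlled over an infinite length. We do this by means of an adiabatic invariant, derived from a Rellich identity (Proposition \ref{prop:adiabatic}).

Third, on a closed tube the ripple has to be periodic. We achieve this by dilating each component of $\cP$ so that the total phase of the ripple is an odd multiple of $\pi$. All equations are solved together by the Schauder--Tychonoff theorem, and no nondegeneracy at infinity is needed.

Some of the ingredients have well known relatives. The logarithmic self-induction of a thin tube is the basis of slender body theory \cite{KR}. Resonances along thin tubes and layers appear in the work of Mazzeo and Pacard \cite{MP} and of Malchiodi and Montenegro \cite{MM}, and ripples at infinity in Beale's solitary waves \cite{Be}. Thin knotted tubes were used by Enciso and Peralta-Salas \cite{EP} for the Euler equations. Our method does not produce holes of genus at least two or examples with connected boundary.

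In Section \ref{s:tubes} we define a class of tubes, and in Section \ref{s:potential} we expand their potential. Section \ref{s:linear} inverts the linearization at the cylinder. Section \ref{s:adiabatic} establishes the adiabatic invariant, and Section \ref{s:existence} completes the proofs. The appendix contains the facts about Bessel functions that we use.

\section{A class of thin tubes}\label{s:tubes}

\subsection{Scales and conventions}
We fix a generic $\cP$. After a similarity, its edges have length at least $10$ and the origin lies on none of its lines. For $z=(z_j)$ with $|z_j-1|\le c_1$, let $\cP^z$ be obtained by dilating the $j$-th component $\cP_j$ by the factor $z_j$ about one of its vertices. We take $c_1$ so small that all $\cP^z$ are generic and their lines avoid the origin. We also fix $\alpha\in(0,1)$, a smooth even cutoff $0\le\chi\le1$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and an even mollifier $\eta$ supported in $[-1,1]$.

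To each vertex $p$ we attach four \emph{arms}, parametrized by arclength $s\ge0$. Two \emph{inner} arms start from a common point, and their lengths are half the lengths of the two edges of $\cP^z$ at $p$. Two \emph{outer} arms start from another common point and are infinite. Joining the inner arms which belong to the same edge, we get one closed wire for each $\cP_j$, and $m$ open wires. Their union is $\Gamma$.

Let $2\beta_p$ be the exterior angle at $p$, and put
\[
L_0=\log\tfrac1\e,\qquad d=d_p=\e^{1-(\cos2\beta_p)^{1/4}} .
\]
The \emph{junction zone} of an arm is $s\le1/L_0$, its \emph{middle zone} is $1/L_0\le s\le L_0$, and its \emph{end} is $s\ge L_0$. We fix a smooth function $\ell$ on $\Gamma$, nondecreasing in $s$, with $|\de_s^j\ell|\le C_j\ell^{1-j}$ and $\ell=(s^2+d^2L_0)^{1/2}$ for $s\le\frac12$. For $s\ge1$ we require $\ell=1$ on inner arms and $\ell=s$ on outer arms. Set
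\begin{equation}\label{eq:scales}
L=\log\frac\ell\e,\quad \vr=\e\Big(\frac L{L_0}\Big)^{n-1},\quad \delta=\frac\vr\ell,\quad a=L^{-\frac32(m-1)},\quad\Lambda=\frac{a^{3/4}}{\delta},
\end{equation}
where $n$ is a fixed smooth function of $\ell$, equal to $2$ for $\ell\le1$ and to $m$ for $\ell\ge2$. Then $L\ge cL_0$, $\log\Lambda=L+O(\log L)$, and $\delta$ is smaller than any fixed power of $a$. Moreover
\begin{equation}\label{eq:rho3a2}
\vr^3a^2\asymp\e^3L_0^{-3(m-1)}\qquad\text{on all of }\Gamma .
\end{equation}
If $\omega$ is a product of powers of $L$ and $\vr$, then
\begin{equation}\label{eq:slow}
\omega(x')\le C\big(1+|\log(\ell(x')/\ell(x))|\big)^C\,\omega(x)\qquad\text{for }x,x'\in\Gamma .
\end{equation}

Constants $c,C$ depend only on $\cP$ and the fixed choices, and $o(1)$ tends to zero with $\e$, uniformly on $\Gamma$. We write
\[
A\preceq A'\qquad\text{if}\qquad|A|\le CL^{\kappa_0}A'\quad\text{with an \emph{absolute} exponent }\kappa_0 .
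\]
Only finitely many such exponents occur, and they do not depend on $m$. We choose $m_0$ so large that $A\preceq a^{1/20}$ always implies $|A|\le CL^{-2}$.

\subsection{The wires}
Each arm $\gamma$ carries a parallel frame $(T,e_1,e_2)$ as in \cite{Bi}, so that
\[
\gamma'=T,\qquad T'=k_1e_1+k_2e_2,\qquad e_i'=-k_iT .
\]
We prescribe the curvature $k=(k_1,k_2)$ as a model term plus a measurable error $g$.

\emph{The model junction.} Use Cartesian coordinates centred at the vertex $p$ of $\cP^z$, in which the two edges have directions $(\sin\beta_p,0,\pm\cos\beta_p)$. The four arms start at $(\pm d,0,0)$ with $T=(0,0,\pm1)$. The inner arms start at $(d,0,0)$ with $e_1=(1,0,0)$, the outer arms start at $(-d,0,0)$ with $e_1=(-1,0,0)$, and $e_2=(0,1,0)$. Let
\begin{equation}\label{eq:model}
h'=\sin\beta,\qquad\beta'=\frac{\cos2\beta}{h\cos\beta\,\log(h/\e)},\qquad h(0)=d,\quad\beta(0)=0 .
\end{equation}
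The model arms have curvature $(\beta',0)$, tangent $(\pm\sin\beta,0,\pm\cos\beta)$ and first coordinate $\pm h$. The system \eqref{eq:model} has the first integral
\[
\cos2\beta=\Big(\frac{\log(d/\e)}{\log(h/\e)}\Big)^4 .
\]
In the junction zone this gives $\beta^2\asymp\log(h/d)/L_0$, and hence $s\asymp(h-d)/\beta$. With $\vt:=\beta+L_0^{-1/2}$ we obtain
\begin{equation}\label{eq:modelbounds}
h\asymp\vt\ell,\qquad\beta'\asymp\frac1{L\vt\ell},\qquad\beta(1/L_0)=\beta_p+o(1).
\end{equation}
Outside the junction zones we set $\vt=1$.

\emph{Admissible errors.} With a constant $M$ to be fixed in Lemma \ref{lem:g}, put
\[
E=L_0^{-1/10}\vt^{1/10}e^{M\beta},\qquad E_1=\frac{d(\beta E)}{d\beta}=E\Big(1+\frac\beta{10\vt}+M\beta\Big).
\]
Then $L_0^{-3/20}\le E\le E_1=o(1)$. We require
\begin{equation}\label{eq:g}
|g|\le E_1\beta',\qquad|g|\le L_0^{-1/2}\ell^{-1},\qquad|g|\le L^{-4/3}s^{-1}
\end{equation}
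in the junction zone, the middle zone and the end, respectively. The wires are built from $(g,z)$ in three steps.

\emph{Step 1.} Put $k=(\beta',0)+g$ in the junction zone and $k=g$ in the middle zone. The frame solves a linear equation with skew-symmetric coefficients. So in the junction zone its distance from the model frame is at most $\int_0^s|g|$. Integrating once more, we get
\begin{equation}\label{eq:dev}
|\text{frame}-\text{model frame}|\le\beta E,\qquad|\gamma-\text{model arm}|\le E\,(h-d)\frac{\beta}{\sin\beta}.
\end{equation}
In the middle zone $T$ turns by $o(1)$. There the arms are therefore $C^1$-close to the corresponding half-edges and rays of $\cP^z$.

\emph{Step 2.} We move the four arms of each vertex by a rigid motion close to the identity, so that the two inner arms of every edge get a common endpoint and opposite tangents. For the $i$-th edge of a component, the relative motions which achieve this are $R_i(\theta_i)Q_i$. Here $Q_i$ is close to the identity and continuous in $(g,z)$, and $R_i(\theta_i)$ is the rotation about the final tangent line of the first arm. We fix the first vertex and have to solve $\prod_iR_i(\theta_i)Q_i=\mathrm{Id}$. By (P3), six of the edges give a basis of the Lie algebra. We set the other $\theta_i$ equal to zero, and the implicit function theorem gives a small solution, continuous in $(g,z)$. The coordinates of each junction are moved along with it.

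\emph{Step 3.} Let $T_1,\dots,T_{2m}$ be the tangents of the outer arms, and let $W=-\sum_{i<j}\log(1-T_i\cdot T_j)$. On the ends we prescribe
\begin{equation}\label{eq:ends}
T_j'=-\frac{\nabla_jW}{sL}+g_{j,1}e_1+g_{j,2}e_2,\qquad-\nabla_jW=\sum_{i\ne j}\frac{(T_j-T_i)^\perp}{1-T_i\cdot T_j},
\end{equation}
where $\perp$ is the projection orthogonal to $T_j$. Then $W'\le\frac14sL\sum_j|g_j|^2\le Cs^{-1}L^{-5/3}$, which is integrable. By (P2), $W$ is bounded at $s=L_0$. So the solution is global, and $|T_i-T_j|\ge c$ for all $s\ge L_0$.

In all zones we now have
\begin{equation}\label{eq:kbound}
|k|\le CL^{-1/2}\ell^{-1}.
\end{equation}
Hence $|T(s')-T(s)|\le CL^{-1/2}(1+|\log(s'/s)|)^2$ on each arm, with $L=L(s)$. By integration,
\begin{equation}\label{eq:ray}
\begin{aligned}
|\gamma(s')-\gamma(0)-s'T(s)|&\le CL^{-1/2}(s+s')\log^2(2+s'/s),\\
|\gamma(s)-\gamma(0)|&=s\,(1+O(1/L)).
\end{aligned}
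\end{equation}

For $x\in\Gamma$, the \emph{own arc} of $x$ consists of the points on the same wire within arclength $\ell(x)/4$. If $x$ is in a junction zone, its \emph{partner} $\hat x$ is the corresponding point on the other wire of the junction. The \emph{partner arc} consists of the points within arclength $\ell(x)/4$ of $\hat x$. All other points are \emph{remote}.

\begin{Lemma}\label{lem:geometry}
The closed wires form a link isotopic to $\cP$, at distance $o(1)$ from $\cP^z$. For $x,x'\in\Gamma$ we have
\[
|x-x'|\ge c|s-s'|,\qquad|x-x'|\ge c(\vt\ell+|s-s'|),\qquad|x-x'|\ge c(\ell(x)+\ell(x'))
\]
if $x'$ is on the own arc, on the partner arc, or remote, respectively. Here $|s-s'|$ is the arclength from $x$, respectively $\hat x$, to $x'$.
\end{Lemma}

\begin{proof}
In a junction, \eqref{eq:dev} shows that both wires are graphs of bounded slope over the third axis, with first coordinates $\pm(1+o(1))h$. This gives the estimates there. In the middle zones they follow from Step 1 and (P2). On the ends they follow from \eqref{eq:ray} and $|T_i-T_j|\ge c$. The closed wires are $C^1$-close to $\cP^z$ away from the vertices and are graphs near them, which gives the isotopy.
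\end{proof}

The set $\{\ell\le R\}$ has length at most $CR$. So, for $\omega$ as in \eqref{eq:slow} and $j\ge2$,
\begin{equation}\label{eq:remote}
\int_{\text{remote}}\frac{\omega(x')\,ds'}{|x-x'|^j}\le C\omega\,\ell^{1-j},\qquad\int_{\text{partner arc}}\frac{\omega(x')\,ds'}{|x-x'|^j}\le C\omega\,(\vt\ell)^{1-j}.
\end{equation}
We recall that $\vt\ge cL^{-1/2}$.

\subsection{The tubes}
The radius of the tubes is $\rho=\vr e^\psi$. We call $x,x'$ \emph{neighbours} if $\ell(x)\le\ell(x')\le2\ell(x)$, and either $\ell(x)\ge1$ or both lie on arms of the same vertex. We require
\begin{equation}\label{eq:psi}
|\psi|\le1,\qquad|\psi''|\le CL\ell^{-2},\qquad|\psi(x)-\psi(x')|\le L(x)^{-2/3}\ \text{ for neighbours}.
\end{equation}
On each wire we use the parameter $\tau$ with $d\tau=ds/\rho$, starting from a vertex, and a parallel frame along the whole wire. A dot denotes $\de_\tau$. We put $\mu=\dot\rho/\rho$ and $\kappa=\rho k$. By \eqref{eq:kbound}, \eqref{eq:psi} and interpolation,
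\begin{equation}\label{eq:mu}
|\kappa|\le CL^{-1/2}\delta,\qquad|\mu|\le CL^{1/2}\delta,\qquad|\dot\mu|\le CL\delta^2 .
\end{equation}
Since $\kappa$ is only bounded, we mollify the frame in $\tau$ and put $\tilde e_i=\eta*e_i$. Then $\tilde e_i-e_i$ and all derivatives of $\tilde e_i$ have the form $O(\delta)T+O(\delta^2)$. We use the coordinates
\[
\Psi(\tau,\xi)=\gamma+\rho\,(\xi_1\tilde e_1+\xi_2\tilde e_2),\qquad\xi=r\hat\xi,\quad\hat\xi=(\cos\theta,\sin\theta).
\]
By \eqref{eq:mu} and Lemma \ref{lem:geometry}, they are valid for $r\le2/(L\delta)$, and this region meets no other part of $\Gamma$. The surface $\Sigma$ is given by $r=1+\vp(\tau,\theta)$. We denote its parametrization by $X(\tau,\theta)$ and its exterior by $\Omega$.

On a closed wire we let $\tau$ run over $\R$. \emph{Periodic} then means invariant under the translation by the period $\cT$, combined with the rotation by the holonomy of the frame. All operators below commute with this map.

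For a function $f(\tau,\theta)$, let $f^0$ be its mean in $\theta$ and $f^\perp=f-f^0$. We write $\|f\|$ for the $C^{1,\alpha}$ norm on $[\tau-1,\tau+1]\times S^1$, regarded as a function of $\tau$. Let $\lambda_*$ and $c_*\ne0$ be the constants of the appendix, and let $P=c_*(\de_\tau^2+\lambda_*^2)$. We call $\Sigma$ \emph{admissible} if \eqref{eq:g} and \eqref{eq:psi} hold and $\vp^0=y+w$, where
\begin{equation}\label{eq:adm}
\|y\|+\|\ddot y\|\le Ca,\quad\|Py\|\le CL^{4/3}a^{3/2},\quad\|w\|\le CL^{7/5}a^{3/2},\quad\|\vp^\perp\|\le C\delta .
\end{equation}
The function $y$ is the ripple. An admissible $\Sigma$ is an embedded $C^{1,\alpha}$ surface. Let $2\pi\rho\,q$ be its area per unit length of $\Gamma$. Then $q=1+\vp^0+O(a^2)$, and so
\begin{equation}\label{eq:q}
q-1=-\lambda_*^{-2}\ddot y+O(L^{7/5}a^{3/2}).
\end{equation}

We fix $c_2>0$ such that $\gamma(\tau+t)$ lies on the own arc of $\gamma(\tau)$ for $|t|\le3c_2/\delta$. For such $t$ put
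\[
\Delta=\gamma(\tau+t)-\gamma(\tau),\qquad h_1=\frac{\rho(\tau+t)}{\rho(\tau)},\qquad h_2=\frac{|\Delta|}{\rho(\tau)|t|}.
\]

\begin{Lemma}\label{lem:h}
We have $h_i\asymp1$, $h_1=1+\mu t+O(L\delta^2t^2)$ and $h_2=1+\frac12\mu t+O(L\delta^2t^2)$. For fixed $t$,
\[
|\de_\tau h_i|\le C\min(L\delta^2|t|,L^{1/2}\delta),\qquad|\de_\tau^2h_i|\le CL\delta^2 .
\]
Moreover $|\Delta\cdot\tilde e_i(\tau)|\le C\vr L^{-1/2}\delta(1+t^2)$.
\end{Lemma}

\begin{proof}
For $h_1$ use $\de_\tau\log h_1=\mu(\tau+t)-\mu(\tau)$ and \eqref{eq:mu}. Next,
\[
h_2^2=t^{-2}\int_0^t\!\!\int_0^th_1(t_1)h_1(t_2)\Big(1-\tfrac12|T(\tau+t_1)-T(\tau+t_2)|^2\Big)dt_1dt_2 .
\]
This gives all claims on $h_2$ except the one on $\de_\tau^2h_2$. The bound on $\Delta\cdot\tilde e_i$ follows from the bound on $\kappa$. Finally, $\de_\tau^2|\Delta|^2=2|\dot\Delta|^2+2\Delta\cdot\ddot\Delta$ and $\ddot\gamma=\rho(\mu T+\kappa_1e_1+\kappa_2e_2)$. At both endpoints $\Delta\cdot e_i=O(\vr\delta t^2)$, so this expression is $O(\vr^2L\delta^2t^2)$.
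\end{proof}

\section{Representation of the potential on the tubes}\label{s:potential}

Let $\Sigma$ be admissible. We define
\begin{equation}\label{eq:u}
u(x)=\e L_0-\frac1{4\pi}\int_\Sigma\Big(\frac1{|x-X|}-\frac1{|\gamma|}\Big)d\sigma,\qquad\cE(\tau,\theta)=\frac{u(X(\tau,\theta))}{\rho(\tau)} .
\end{equation}
The integral converges by \eqref{eq:remote}. The function $u$ is continuous, harmonic off $\Sigma$, and $C^{1,\alpha}$ up to $\Sigma$ from both sides. Across $\Sigma$ its gradient jumps by the unit normal $\nu$ pointing into $\Omega$. We wish to solve $\cE=0$.

\subsection{The far field}
For $x=\gamma(\tau)$, let $\chi_\tau=\chi((\tau'-\tau)/\Lambda(\tau))$ on the own arc, and $\chi_\tau=0$ elsewhere. Put
\begin{align*}
U(\tau)&=\e L_0-\frac12\int_\Gamma\Big(\frac{1-\chi_\tau}{|x-x'|}-\frac1{|x'|}\Big)\rho q\,ds',\\
F(\tau)&=\frac1{\rho(\tau)}\int_\Gamma(1-\chi_\tau)\frac{x-x'}{|x-x'|^3}\,\rho q\,ds',\qquad\sF=(F\cdot\tilde e_1,F\cdot\tilde e_2).
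\end{align*}
Let $U_1$ be defined like $U$, with $q$ replaced by $1$. We also set
\begin{equation}\label{eq:Ubar}
\bar U(R)=\e L_0+\frac12\sum_j\int_1^R\rho_j(s)\frac{ds}s .
\end{equation}
The sum is over the four arms of the vertex under consideration if $R\le1$, and over the $2m$ outer arms if $R\ge1$.

\begin{Lemma}\label{lem:U}
\begin{itemize}
\item[(i)] $U=\bar U(\ell)+O(\vr\log L)$.
\item[(ii)] Let $|x|$ be large, and evaluate the weights at $\ell=|x|$. Then $|u(x)|\le C\vr L$ and $u(x)\le\bar U(|x|)+C\vr\log L$. If $\dist(x,\Gamma)\ge|x|/L$, then $u(x)=\bar U(|x|)+O(\vr\log L)$.
\item[(iii)] $|\dot U|\le C\vr\delta L^{1/2}\log L$, $|\ddot U|\le C\vr\delta^2L^{7/5}$, and $\dot U-\dot U_1\preceq\vr\delta a^{3/4}$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) The own arc and the partner arc contribute $O(\vr\log L)$, because $\log(1/a)+\log(1/\vt)\le C\log L$.

Let $\ell\le1$. On the four arms, in the range $C\ell\le s'\le1$, \eqref{eq:ray} gives $|x-x'|=s'(1+O(1/L+\ell/s'))$. This range produces the sum in \eqref{eq:Ubar}, up to $O(\vr)$. Now let $\ell\ge1$. On the outer arms, in the range $1\le s'\le\ell$, we have $|x'|^{-1}=(1+O(1/L(x')+1/s'))/s'$. This again produces the sum, up to $O(\vr)$. In both cases all other terms are $O(\vr)$, by \eqref{eq:remote} and $q=1+O(a)$.

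(ii) The proof is the same. The part of $\Sigma$ within distance $c|x|$ of $x$ contributes a negative term of size at most $C\vr L$.

(iii) We split the integrals by the cutoff $\chi(t\delta/c_2)$, where $t=\tau'-\tau$. In the outer parts we differentiate with $x'$ fixed. By \eqref{eq:remote}, the $j$-th derivative of the outer part of $U_1$ is $O(\vr(L^{1/2}\delta)^j)$ for $j=1,2$. For $U-U_1$ there is an extra factor $a$. The inner part of $U_1$ is
\begin{equation}\label{eq:inner}
-\frac\rho2\int\big(\chi(t\delta/c_2)-\chi(t/\Lambda)\big)\frac{h_1^2}{h_2}\,\frac{dt}{|t|}.
\end{equation}
We differentiate it with $t$ fixed. By Lemma \ref{lem:h}, its $j$-th derivative is $O(\vr(L^{1/2}\delta)^j\log L)$.

The inner part of $U-U_1$ has the form $\int H(\tau,\tau')(q(\tau')-1)\,d\tau'$. The norms of $\de_\tau^jH$ and $\de_{\tau'}\de_\tau^jH$ in $L^1(d\tau')$ are $O(\vr\Lambda^{-j})$ and $O(\vr\Lambda^{-j-1})$. We insert \eqref{eq:q} and integrate the term $\ddot y$ by parts. The $j$-th derivative is then $O(\vr L^{7/5}a^{3/2}\Lambda^{-j})$. Since $\Lambda^{-1}=\delta a^{-3/4}$, the claims follow.
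\end{proof}

\begin{Lemma}\label{lem:F}
We have
\begin{equation}\label{eq:Fbounds}
|\sF|\le\frac C{\vt\ell},\qquad|\de_\tau(\rho\sF)|\le\frac{CL^{-1/2}\delta}\Lambda,\qquad|\de_\tau^2(\rho\sF)|\le\frac C{\Lambda^2}.
\end{equation}
\begin{itemize}
\item[(i)] Let $x$ be in a junction zone, with $\vt\le L_0^{-1/4}$. Let $\mathbf w$ be the component of $x-\hat x$ orthogonal to the tangent at $\hat x$. Then
\[
\sF_i=\frac{2\mathbf w\cdot e_i}{|\mathbf w|^2}+O\Big(\frac{L^{-1/4}}h\Big).
\]
\item[(ii)] Let $x$ be in a junction zone with $\vt\ge L_0^{-1/4}$, or on an end. Let $T_j$ be the tangents, at the same value of $s$, of the three other arms of the junction, respectively of the other outer arms. Then
\[
\sF_i=\frac1s\sum_j\frac{(T-T_j)\cdot e_i}{1-T\cdot T_j}+O\Big(\frac{L^{-1/2}\log L}{\vt^2s}\Big).
\]
\end{itemize}
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:h}, the own arc contributes to $\rho\sF$ the integral over $\Lambda\le|t|\le C/\delta$ of a function of size $L^{-1/2}\delta/|t|$. Its derivative in $\tau$, with $x'$ fixed, is $O(L^{-1/2}\delta/t^2)$. So the own arc contributes $O(L^{-1/2}\ell^{-1}\log L)$ to $\sF$. Together with \eqref{eq:remote} this gives the first two bounds in \eqref{eq:Fbounds}. The third follows by direct differentiation. Since $|F|\le C/(\rho\Lambda)$, replacing $\tilde e_i$ by $e_i$ changes $\sF$ only by $O(1/(\ell\Lambda))$.

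If $x,x'$ lie on arms of the same vertex, or if both have $\ell\ge1$, then \eqref{eq:psi} gives
\[
\frac{\rho(x')q(x')}{\rho(x)}=1+O\Big(L^{-2/3}\big(1+|\log(\ell(x')/\ell(x))|\big)^C\Big).
\]
So we may replace this density by $1$ in (i) and (ii). We also use that the kernel $\zeta/|\zeta|^3$ changes by at most $C|\zeta-\zeta'|\min(|\zeta|,|\zeta'|)^{-3}$ when $\zeta$ is replaced by $\zeta'$.

(i) The tangent line at $\hat x$ produces the field $2\mathbf w/|\mathbf w|^2$. Replacing the partner arc by this line costs
\[
C\int_0^\ell\frac{L^{-1/2}\ell^{-1}t^2}{(h+t)^3}\,dt+\frac C\ell\le\frac C\ell .
\]
The remote points also contribute $O(1/\ell)$, and $1/\ell\le C\vt/h$.

(ii) For unit vectors $T\ne T_j$,
\[
\int_0^\infty\frac{sT-s'T_j}{|sT-s'T_j|^3}\,ds'=\frac1s\,\frac{T-T_j}{1-T\cdot T_j}.
\]
We replace $x$ by $sT$, and the arms by the rays in the directions $T_j$ and $T$. The rays start at the centre of the junction, respectively at the origin. The starting points of the arms are within $CL^{-1/2}s$ of that point, because $d/s\le e^{-c\sqrt{L_0}}$ in the first case and $s\ge L_0$ in the second. By \eqref{eq:ray}, the error outside the own arc is at most
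\[
C\int_0^\infty\frac{L^{-1/2}(s+s')\log^2(2+s'/s)}{(\vt s+|s-s'|)^3}\,ds'\le\frac{CL^{-1/2}}{\vt^2s}.
\]
The ray in direction $T$ produces no normal field. The parts of $\Gamma$ and of the rays not yet accounted for contribute $O(1)$ in the first case and $O(s^{-2})$ in the second. Both are $O(1/(L_0s))$, and on the ends $s^{-2}\le CL^{-1/2}/s$.
\end{proof}

The next lemma shows that the class \eqref{eq:g} is stable under the rule ``curvature equals normal field divided by $L$''.

\begin{Lemma}\label{lem:g}
Let $M$ be fixed large enough and $\e$ be small. If
\begin{equation}\label{eq:ksharp}
|k^\sharp-\sF/L|\le CL^{-3/2}\ell^{-1}\log L,
\end{equation}
then $g^\sharp:=g+k^\sharp-k$ satisfies \eqref{eq:g}.
\end{Lemma}

\begin{proof}
The function $g^\sharp$ is $k^\sharp$ minus the model term. In the middle zone $|g^\sharp|\le C/(L\ell)$. On the ends, Lemma \ref{lem:F}(ii) and \eqref{eq:ends} give $|g^\sharp|\le CL^{-3/2}s^{-1}\log L$. It remains to treat the junction zone. There the error in \eqref{eq:ksharp} is $O(\beta'L^{-1/2}\log L)$, and $\log(h/\e)=L+O(\log L)$.

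Let $\vt\le L_0^{-1/4}$. We may assume that $x$ is on an inner arm, since the estimates are symmetric. By \eqref{eq:dev},
\[
|\mathbf w-(2h,0,0)|\le2E(h-d)+CL^{-1/4}h .
\]
We use the identity $\big|\zeta/|\zeta|^2-\zeta'/|\zeta'|^2\big|=|\zeta-\zeta'|/(|\zeta||\zeta'|)$. Since $\beta'=(1+O(L^{-1/2}))/(hL)$, Lemma \ref{lem:F}(i) gives
\[
|g^\sharp|\le\beta'\Big(E\big(1-\tfrac dh\big)+CE^2+CL^{-1/4}\Big).
\]
Now $E^2+L^{-1/4}=o(E)$. Moreover $d/h+\beta/\vt\ge c$, because $\beta\ge cL_0^{-1/2}$ when $h\ge2d$. Hence $|g^\sharp|\le E_1\beta'$.

Let $\vt\ge L_0^{-1/4}$. For the model arms, the sum in Lemma \ref{lem:F}(ii) equals $(\cot\beta-\tan\beta,0)$. By \eqref{eq:ray}, $h=(1+O(L^{-1/4}))s\sin\beta$. So
\[
\frac{\cot\beta-\tan\beta}{sL}=\big(1+O(L^{-1/4})\big)\beta' .
\]
The actual tangents and frames differ from the model by at most $\beta E$. The partner's term is $2(T-T_j)/|T-T_j|^2$, and $|T-T_j|=2\sin\beta$ in the model. By the identity above, this term changes by at most $\beta^{-1}E(1+C\beta^2+CE)$. The two other terms and the frame cause a change of $O(E)$. As $\cos2\beta\ge c$, we obtain
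\[
|g^\sharp|\le\beta'\big(E(1+C'\beta+CE)+CL^{-1/4}\log L\big).
\]
For small $\e$ the constant $C'$ does not depend on $M$, and we take $M=C'$. Since $\beta/\vt\ge\frac12$ and $E^2+L^{-1/4}\log L=o(E)$, again $|g^\sharp|\le E_1\beta'$.
\end{proof}

\subsection{The near field}
For two points of the unit cylinder whose coordinates differ by $(t,\theta')$, let $D=(t^2+2-2\cos\theta')^{1/2}$ be their distance. We define
\begin{align*}
\cL\vp&=\frac1{4\pi}\iint\chi(t/\Lambda)\Big[\frac{1-\cos\theta'}{D^3}\big(\vp+\vp_1\big)-\frac{\vp_1}D\Big]dt\,d\theta',\\
\cB\kappa&=\int B_\Lambda(t)\,\kappa(\tau+t)\,dt,\qquad B_\Lambda(t)=\int_{|t|}^\infty\chi(t'/\Lambda)\,b(t')\,(t'-|t|)\,dt' .
\end{align*}
Here $\vp_1=\vp(\tau+t,\theta+\theta')$, $\Lambda=\Lambda(\tau)$, and
\[
b(t)=\frac1{4\pi}\int\frac{1-\cos\theta'}{D^3}\,d\theta'=\frac1{2|t|^3}+O(|t|^{-5}).
\]
In particular $2\int B_\Lambda=\log\Lambda+O(1)$ and $\int|t|B_\Lambda\le C\Lambda$. Finally we put
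\begin{equation}\label{eq:N}
N=\log\Lambda+c_0,\qquad c_0=\frac12\int\Big(\frac1{\sqrt{1+t^2}}-\frac{1-\chi(t)}{|t|}\Big)dt .
\end{equation}

\begin{Proposition}\label{prop:expansion}
For every admissible $\Sigma$,
\begin{equation}\label{eq:expansion}
\cE=\frac U\rho-N+\cL\vp+\Big(\frac12\rho\sF-\cB\kappa\Big)\cdot\hat\xi+\cR,
\end{equation}
where $\|\cR\|\le CLa^{3/2}$ and $\|\cR^\perp\|\preceq\delta a^{3/4}$.
\end{Proposition}

\begin{proof}
We split the kernel $|x-X|^{-1}$ in \eqref{eq:u} by $\chi_\tau$. In the far part we move the charges from $X$ to $\gamma$. The resulting change is harmonic and $O(\rho/\Lambda)$ in the ball of radius $c\rho\Lambda$ about $\gamma(\tau)$. By Taylor's formula, the far part therefore contributes
\[
\frac U\rho+\frac12(1+\vp)\rho\sF\cdot\hat\xi
\]
to $\cE$, up to a term $O(\Lambda^{-1})$ independent of $\theta$ and a term $O(\Lambda^{-2})$. Differentiating the cutoff only improves these bounds, so they hold in the norm $\|\cdot\|$. Also $\|\vp\rho\sF\|\preceq\delta a$.

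For the near part we fix a base point, which we call $\tau=0$. After a similarity, $\gamma(0)=0$, $\rho(0)=1$, and the frame at $0$ is the standard one with $T(0)=\mathbf e_3$. Write $X=(\hat\xi,\tau)+Z$. The near part is $-S(Z)/\rho(\tau)$, where
\[
S(Z)=\frac1{4\pi}\int\chi_\tau\,\frac{d\sigma'}{|X-X'|} .
\]
For $|\tau|\le1$ the factor $1/\rho(\tau)$ is independent of $\theta$, and it equals $1+O(L^{1/2}\delta)$ in $C^{1,1}$. So it only affects $\cR$. We have $S(0)=N+O(\Lambda^{-2})$.

We decompose $S=\sum_RS_R$ by a dyadic partition of unity in $\tau'$. The first piece is supported in $|\tau'|\le16$, and the others in $R\le|\tau'|\le4R$ with $8\le R\le4\Lambda$. Let $|Z|_R$ be $|Z(0,0)|$ plus the supremum of the local $C^\alpha$ norms of $\nabla Z$ over $|\tau|\le4R$. We claim that on a ball $|Z|_R\le c$, the map $S_R$ with values in $C^{1,\alpha}([-1,1]\times S^1)$ has first and second derivatives bounded by $C$. We also claim that those of $S_R^\perp$ are bounded by $C/R$.

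For the first piece we use a theorem of Lanza de Cristoforis and Rossi \cite{LR}. It says that the single layer potential on an embedded sphere, pulled back to the sphere, depends analytically in $C^{1,\alpha}$ on the $C^{1,\alpha}$ embedding and the $C^\alpha$ density. To apply it, close up a finite cylinder with caps and extend $Z$ linearly. The other pieces are potentials which are harmonic in the ball of radius $R/2$. They are bounded there together with their derivatives in $Z$, so their spatial derivatives are $O(1/R)$. Subtracting the value at the origin does not change $S_R^\perp$. This proves the claim.

Write $Z=Z^a+Z^b$, where $Z^a$ is the axially symmetric displacement obtained for $\kappa=\vp^\perp=0$. Let $\zeta(\tau)\in\R^2$ solve $\ddot\zeta=\kappa$ with $\zeta(0)=\dot\zeta(0)=0$. Put $\sigma_R=a+L^{1/2}\delta R$, which is small. By \eqref{eq:mu} and \eqref{eq:adm}, $|Z^a|_R\le C\sigma_R$ and $|Z^b|_R\le C\delta R$. More precisely, in the norm $|\cdot|_R$,
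\begin{align*}
Z^a&=(\vp^0+\mu(0)\tau)\hat\xi+\tfrac12\mu(0)\tau^2\mathbf e_3+O(\sigma_R^2),\\
Z^b&=\vp^\perp\hat\xi+\zeta-\big((\eta*\dot\zeta)\cdot\hat\xi\big)\mathbf e_3+O(\delta R\,\sigma_R).
\end{align*}
We apply Taylor's formula to each $S_R$, and use $S_R^\perp(Z^a)=0$. The remainders sum to $C\sum_R\sigma_R^2\le CLa^{3/2}$. Their parts with zero mean sum to $C\sum_R\delta\sigma_R\preceq\delta a^{3/4}$.

It remains to evaluate, on the explicit terms, the first variation
\[
-S'(0)Z=\frac1{4\pi}\int\chi_\tau\Big[\frac{(x-x')\cdot(Z(x)-Z(x'))}{D^3}-\frac{\dv Z(x')}D\Big]d\sigma' .
\]
Here $\dv$ is the tangential divergence on the cylinder. For $Z=\vp\hat\xi$ we get $\cL\vp$. For $Z=\mu(0)\tau\hat\xi$ we get $\mu(0)\tau\,\cL1\preceq\delta$, independent of $\theta$. For $Z=\zeta$ the divergence vanishes, and we get
\[
\hat\xi\cdot\int\chi(t/\Lambda)b(t)\big(\zeta(\tau)-\zeta(\tau+t)\big)dt=-\cB\kappa\cdot\hat\xi .
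\]
For $Z=f\mathbf e_3$, an integration by parts in $t$ leaves
\[
\frac1{4\pi\Lambda}\iint\chi'(t/\Lambda)\,\frac{f(x')-f(x)}D\,dt\,d\theta' ,
\]
and $\chi'$ is odd. For $f=\frac12\mu(0)\tau^2$ this is $O(|\mu(0)|)$ and independent of $\theta$. For $f=(\eta*\dot\zeta)\cdot\hat\xi$ it is $O(\delta\Lambda^{-2})$, because $\int D^{-1}e^{i\theta'}d\theta'=O(|t|^{-3})$. All these terms can be included in $\cR$.
\end{proof}

\section{The linearization at the cylinder}\label{s:linear}

For constant $\Lambda$, the operator $\cL$ is a convolution on $\R\times S^1$. Let $V_{j,\Lambda}(\lambda)$ be its eigenvalue on $e^{i(\lambda\tau+j\theta)}$, and let $V_j$ be the limit as $\Lambda\to\infty$, which is computed in the appendix. The only zeros are $V_{\pm1}(0)=0$, due to translations, and $V_0(\pm\lambda_*)=0$, the kernel found in \cite{FMW}. The former is compensated by $\kappa$, and the latter by $y$.

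\begin{Lemma}\label{lem:linear}
On each wire there are linear operators $\cG_0$ and $\cG_\perp$ with the following properties. Let $\omega$ be a fixed product of powers of $L$ and $\delta$, and let $\|f\|\le\omega$.
\begin{itemize}
\item[(i)] If $f=f^0$, then $\|\cG_0f\|\le C\omega\log L$. If $y$ satisfies the bounds in \eqref{eq:adm}, then
\[
\|\cL(y+\cG_0Py)-Py\|\le Ca^2 .
\]
\item[(ii)] If $f=f^\perp$, then $(\vp,\kappa)=\cG_\perp f$ satisfies $\vp=\vp^\perp$ and
\[
\cL\vp-\cB\kappa\cdot\hat\xi=f,\qquad\|\vp\|+|\kappa|\le C\omega\log L .
\]
\end{itemize}
\end{Lemma}

\begin{proof}
First let $\Lambda$ be constant. For $1\le|t|\le\Lambda$, the kernels of $-V_{0,\Lambda}$ and of $2\widehat B_\Lambda$ equal $1/(2|t|)+O(|t|^{-3}+\Lambda^{-1})$. They are locally finite measures supported in $|t|\le2\Lambda$, and for $|t|\ge1$ they satisfy the estimates of a symbol of order $-1$. Hence, for $|\lambda|\le1$, both multipliers equal
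\[
\log\frac1{|\lambda|+\Lambda^{-1}}+O(1).
\]
Their derivatives $\de_\lambda^i(\Lambda\de_\Lambda)^j$ with $i+j\ge1$ are $O((|\lambda|+\Lambda^{-1})^{-i})$.

Fix a small $\lambda_0>0$ and put $\chi_0=\chi(\lambda/\lambda_0)$. We decompose $\chi_0/V_{0,\Lambda}$ and $\chi_0/\widehat B_\Lambda$ dyadically in $|\lambda|+\Lambda^{-1}$. The piece at frequency $2^{-i}$ has a kernel of mass $O(1/i)$ and first moment $O(2^i)$. So both kernels have mass $O(\log\log\Lambda)=O(\log L)$ and first moment $O(\Lambda)$. The same holds for their derivatives $(\Lambda\de_\Lambda)^j$.

Let $P(\lambda)=c_*(\lambda_*^2-\lambda^2)$. For (i) we use the multiplier
\[
G_0=\frac{\chi_0}{V_{0,\Lambda}}+\Big(\frac{1-\chi_0}{V_0}-\frac1P\Big).
\]
By the choice of $c_*$ the bracket is smooth. It equals $2$ plus a symbol of order $-1$, so its kernel is a measure with finite mass and first moment. We have
\[
V_{0,\Lambda}(1+G_0P)-P=(1-\chi_0)(V_{0,\Lambda}-V_0)\frac P{V_0}.
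\]
This operator maps $C^{3,\alpha}$ to $C^{1,\alpha}$ with norm $O(1/\Lambda)$, because the tail $(1-\chi(t/\Lambda))/|t|$ varies on the scale $\Lambda$.

For (ii), we apply $-\chi_0/\widehat B_\Lambda$ to the modes $j=\pm1$ of $f$ to obtain $\kappa$. To the rest of $f$ we apply $1/V_j$ to obtain $\vp$. To bound the latter operator, replace $V_0$ by $\frac12$ and add $\chi(4\lambda/\lambda_0)$ to $V_{\pm1}$. This does not affect the frequencies in question. The new multiplier has no zeros. Its kernel is half the Dirac mass plus a function in $L^1((1+|t|)\,dt\,d\theta)$, since the part of the kernel of $\cL$ with zero mean decays like $|t|^{-3}$. By Wiener's lemma for weighted group algebras \cite{GRS}, the inverse has the same form, with twice the Dirac mass. On functions with zero mean, the cutoff changes $\cL$ by $O(\Lambda^{-2})$.

Now let $\Lambda$ vary. At the point $\tau$ we use the above kernels with $\Lambda=\Lambda(\tau)$, multiplied by $\chi(t\delta/c_2)$. The weight $\omega$ is comparable to $\omega(\tau)$ on their support, so the stated bounds hold. The truncation removes a mass $O(\delta\Lambda)$. On the support of the kernels of $\cL$ and $\cB$, the function $\log\Lambda$ varies by $O(\delta\Lambda)$. These two kernels have mass $O(L)$, and $\cB$ maps $L^\infty$ to $C^{1,1}$. Hence the composition errors have relative size $\preceq\delta\Lambda=a^{3/4}$. In (i) this error acts only on $Py$, and the claim follows. In (ii) we remove it by a Neumann series in the norm $\sup\|f\|/\omega$.
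\end{proof}

\section{An adiabatic invariant}\label{s:adiabatic}

The bound on $Py$ in \eqref{eq:adm} controls the amplitude of the ripple only over intervals of length about $a^{-1/2}$. For true solutions, the following result controls it over all lengths.

\begin{Proposition}\label{prop:adiabatic}
Let $\Sigma$ be admissible with $U=\rho N$, and put $\cJ=\rho^3(\lambda_*^2y^2+\dot y^2)$. Let $\tau_1<\tau_2$ be points on a wire, at most one period apart if the wire is closed. Suppose that $\cE=0$ on $[\tau_1-a(\tau_1)^{-1/3},\tau_2+a(\tau_2)^{-1/3}]$. Then
\[
|\cJ(\tau_2)-\cJ(\tau_1)|\le o(1)\,\e^3L_0^{-3(m-1)} .
\]
\end{Proposition}

\begin{proof}
We compare $u$ with the potential of a line charge,
\[
u_0(x)=\e L_0-\frac12\int_\Gamma\Big(\frac1{|x-x'|}-\frac1{|x'|}\Big)\rho\,ds',\qquad v=u-u_0 .
\]
Both functions are harmonic in $\Omega$. Inside the tube $|u|\le C\rho L$. Suppose that $u$ vanishes on the boundary for a $\tau$-distance $L^2$ on both sides of a point. Then the maximum principle and Schauder estimates show that the interior gradient at this point is $O(Le^{-cL^2})$. By the jump relation, the exterior gradient satisfies
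\begin{equation}\label{eq:bernoulli}
\nabla u=\nu+O(\delta^2)
\end{equation}
at all points of $\Sigma$ used below.

\emph{Step 1: the function $u_0$ near the tube.} For $\frac12\le r\le2$, we write $\odd$ for any function of $(\tau,\xi)$ which is the sum of two terms. The first is odd in $\xi$ and is $\preceq\delta$ together with its $\xi$-gradient. The second is $\preceq\delta^2$. Let $\tilde u_0=u_0\circ\Psi$. We claim that
\begin{equation}\label{eq:u0}
\frac{\de_r\tilde u_0}\rho=\frac1r+\odd,\qquad\frac{\de_\theta\tilde u_0}\rho\preceq\delta,\qquad\frac{\de_\tau\tilde u_0}\rho=\mu\log r+\frac{\dot u_1}\rho+\odd,
\end{equation}
with a function $u_1(\tau)$ such that
\begin{equation}\label{eq:u1}
\dot u_1\preceq\vr\delta a^{3/4},\qquad\ddot u_1\preceq\vr\delta^2 .
\end{equation}

Split the integral by $\chi(t\delta/c_2)$. By \eqref{eq:remote} and Taylor's formula, the outer part equals its value at $\xi=0$ up to terms which are allowed in \eqref{eq:u0}. In the inner part we differentiate with $t$ fixed. Lemma \ref{lem:h} and the bounds on $\tilde e_i$ give
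\[
|\Psi(\tau,\xi)-\gamma(\tau+t)|^2=\rho^2(h_2^2t^2+r^2)(1+\odd),
\]
and the derivatives in $\tau$ and $r$ of the last factor are again of type $\odd$. Next, Lemma \ref{lem:h} shows that
\[
\frac{h_1^2}{(h_2^2t^2+r^2)^{1/2}}-\frac{(1-\chi(t))h_1^2}{h_2|t|}=\frac1{(t^2+r^2)^{1/2}}-\frac{1-\chi(t)}{|t|}+\mu\,O_{\rm odd}+O\Big(\frac{L\delta^2}{1+|t|}\Big),
\]
where $O_{\rm odd}$ is odd in $t$. This identity may be differentiated in $r$, and the $\tau$-derivative of its left side is $O(L\delta^2(1+|t|)^{-2})$. Half of its integral is $c_0-\log r$, up to a term $\preceq\delta^2$. This proves \eqref{eq:u0}, where $u_1+c_0\rho$ is the function $U_1$ with the cutoff $\chi(t)$ in place of $\chi(t/\Lambda)$.

The bound on $\ddot u_1$ follows as in \eqref{eq:inner}. Since $U=\rho N$ and $\frac12\int(\chi(t/\Lambda)-\chi(t))\,dt/|t|=\log\Lambda$, we have
\[
u_1=U_1-U-\frac\rho2\int\big(\chi(t/\Lambda)-\chi(t)\big)\Big(\frac{h_1^2}{h_2}-1\Big)\frac{dt}{|t|}.
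\]
The bound on $\dot u_1$ now follows from Lemmas \ref{lem:h} and \ref{lem:U}(iii).

\emph{Step 2: decay of $\nabla v$.} We claim that
\begin{equation}\label{eq:decay}
\nabla v\preceq\frac a{r^2}+\frac{a^{3/2}}r\qquad\text{for }2\le r\le\frac2{L\delta}.
\end{equation}
Normalize $\rho(\tau)=1$. The charge generating $v$ is the sum of two parts. The first is the line charge $2\pi\rho(q-1)\,ds$. We insert \eqref{eq:q} and integrate by parts along all wires, which gives the bound \eqref{eq:decay} for its field.

The second part consists, for each $\tau'=\tau+t$, of the ring $X(\tau',\cdot)$ minus a point charge of the same mass at $\gamma(\tau')$. On the own arc, its field differs from that of the corresponding charge on the straight unit cylinder by
\[
O\Big(\big(a+L^{1/2}\delta(1+|t|)\big)(r+|t|)^{-3}\Big).
\]
For the straight cylinder these fields are $O((r+|t|)^{-3})$, and their integral over $t\in\R$ vanishes. The rings outside the own arc contribute a term $\preceq\delta^2$. Integration in $t$ gives \eqref{eq:decay}.

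\emph{Step 3: the profile of $\nabla v$.} Fix $\tau$, normalize $\rho(\tau)=1$, and use cylindrical coordinates $(r,\theta,t)$ about the tangent line. Let $y_*(t)$ solve $Py_*=0$ with the Cauchy data of $y$ at $\tau$. Put
\[
v_*=-y_*(t)\,\mathsf k(r),\qquad\mathsf k(r)=K_0(\lambda_*r)/K_0(\lambda_*).
\]
This function is harmonic, and $\mathsf k(1)=1$, $\mathsf k'(1)=-1$. By \eqref{eq:bernoulli} and \eqref{eq:u0}, on $\Sigma$ we have
\begin{equation}\label{eq:gradv}
\nabla v-(y\hat\xi-\dot y\,\mathbf e_3)\preceq a^{3/2}\qquad\text{for }|t|\le L^2a^{-1/4}.
\end{equation}
Also $|y-y_*|+|\dot y-\dot y_*|\preceq a^{3/2}|t|$.

Consider the subharmonic function $|\nabla v-\nabla v_*|$ on the part of $\Omega$ where $r\le a^{-1/4}$ and $|t|\le L^2a^{-1/4}$. It is $\preceq a^{5/4}$ on $\Sigma$, and $\preceq a^{3/2}$ on the lateral boundary by \eqref{eq:decay}. It is bounded on the two lids, whose harmonic measure seen from $|t|\le1$ is $O(e^{-cL^2})$. Therefore
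\begin{equation}\label{eq:profile}
\nabla v-\nabla v_*\preceq a^{5/4}\qquad\text{for }|t|\le1,\ r\le a^{-1/4}.
\end{equation}

\emph{Step 4: a Rellich identity.} Let $\phi(\tau)$ be a smooth cutoff equal to $1$ on $[\tau_1,\tau_2]$, with monotone transitions of unit length. Put $R_1=a(\tau)^{-1/20}$ and
\[
Y=\phi\,Y_0,\qquad Y_0=\chi(L\delta r)\,\dot\gamma+\chi(r/R_1)\sum_i\xi_i\,\de_\tau(\rho\tilde e_i).
\]
This vector field is Lipschitz, and $Y_0=\de_\tau\Psi$ for $r\le R_1$. Since $v$ is harmonic,
\[
\int_\Omega|\nabla v|^2\dv Y-2\,DY(\nabla v,\nabla v)=-\int_\Sigma|\nabla v|^2\,Y\cdot\nu-2(Y\cdot\nabla v)\,\de_\nu v .
\]
Below, $\approx$ means equality up to $\int\rho^3\omega\,(\delta\phi+|\dot\phi|)\,d\tau$ with $\omega\preceq a^{2+1/20}$. Inserting $\nabla v=\nu-\nabla u_0+O(\delta^2)$ on $\Sigma$, we get
\begin{equation}\label{eq:rellich}
\int_\Omega|\nabla v|^2\dv Y-2\,DY(\nabla v,\nabla v)\approx\int_\Sigma(1-|\nabla u_0|^2)\,Y\cdot\nu-2\int_\Sigma\de_\nu v\;Y\cdot\nabla u_0 .
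\end{equation}

We start with the left side. We have $DY_0\preceq\delta R_1$ for $r\le2R_1$, and $DY_0\preceq\delta$ beyond. By \eqref{eq:decay}, the region $r\ge R_1$ contributes $\approx0$. For $r\le R_1$, in the frame at $\tau$,
\[
DY=\dot\phi\,T\otimes T+\phi\,(\mu I+\mathsf K)+\mathsf K',\qquad\mathsf K'\preceq R_1^2\,(\delta|\dot\phi|+\delta^2\phi).
\]
Here $\mathsf K=O(\delta r)$ is linear in $\kappa$. Its entries $(T,e_i)$ and $(e_i,T)$ do not depend on $\xi$, its entry $(T,T)$ is linear in $\xi$, and its other entries vanish. By \eqref{eq:profile} we may replace $\nabla v$ by $\nabla v_*$ and the cross-section by $r\ge1$. The term $\mathsf K$ then integrates to zero in $\theta$. With $\alpha_1=\int_1^\infty\mathsf k'^2r\,dr$ and $\alpha_2=\int_1^\infty\mathsf k^2r\,dr$, the left side of \eqref{eq:rellich} is
\begin{equation}\label{eq:lhs}
\approx2\pi\int\rho^3\Big[\mu\phi\,(\alpha_1y^2+\alpha_2\dot y^2)+\dot\phi\,(\alpha_1y^2-\alpha_2\dot y^2)\Big]d\tau .
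\end{equation}

We turn to the right side. Suppose that a bounded function on $\Sigma$ is independent of $\theta$ up to an error $\preceq\delta$. Since $\|\vp^\perp\|\le C\delta$, its product with a term of type $\odd$ then has $\theta$-mean $\preceq\delta^2$. This applies to $\dot\vp$, to $\de_\nu v$, and to the normalized area element. From the definition of $\Psi$ and \eqref{eq:u0},
\[
Y\cdot\nu\,d\sigma=-\phi\rho^3(1+\odd)\,r\dot\vp\,d\tau\,d\theta,\qquad|\nabla u_0|^2=r^{-2}+\odd,\qquad r=1+\vp .
\]
Now $(r-1/r)\dot\vp$ is the $\tau$-derivative of $\frac12(r^2-1)-\log r=\vp^2+O(|\vp|^3)$. After an integration by parts, the first boundary integral is
\begin{equation}\label{eq:rhs1}
\approx2\pi\int\rho^3(3\mu\phi+\dot\phi)\,y^2\,d\tau .
\end{equation}
In the second, $Y\cdot\nabla u_0=\phi\,\de_\tau\tilde u_0$, and $\de_\nu v-y\preceq a^{3/2}$ by \eqref{eq:gradv}. By \eqref{eq:u0} and \eqref{eq:u1}, this term, including its factor $-2$, is
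\begin{equation}\label{eq:rhs2}
\approx-4\pi\int\rho^3\mu\phi\,y^2\,d\tau-4\pi\int\rho^2\phi\,\dot u_1\,y\,d\tau .
\end{equation}
The last integral is $\approx0$. To see this, write $y=-\lambda_*^{-2}\ddot y+O(|Py|)$, integrate by parts and use \eqref{eq:u1}.

We combine \eqref{eq:rellich}--\eqref{eq:rhs2} with the identity $\alpha_1+\lambda_*^2\alpha_2=1$ from \eqref{eq:alpha}. The result is
\[
\int\dot\phi\,\cJ\,d\tau\approx\int\rho^3\mu\phi\,(\dot y^2-\lambda_*^2y^2)\,d\tau .
\]
Here $\dot y^2-\lambda_*^2y^2=\de_\tau(y\dot y)-yPy/c_*$. So the right side is $\approx0$, by one more integration by parts and \eqref{eq:mu}.

Finally, $\delta\,d\tau\asymp ds/\ell$, and $\int L^{-2}ds/\ell\le C/L_0$ over any wire. By \eqref{eq:rho3a2} and the choice of $m_0$, the total error is $o(1)\e^3L_0^{-3(m-1)}$. The variation of $\cJ$ over the two transition intervals of $\phi$ obeys the same bound, by \eqref{eq:adm}.
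\end{proof}

\section{Existence of exceptional domains}\label{s:existence}

\subsection{The unknowns}
Let $\bar L=L_0$ on closed wires and $\bar L=L_0+\log(2+|\tau|)$ on open wires. Put
\[
\bar a=\bar L^{-\frac32(m-1)},\qquad l=\bar L^{-7/6}\bar a^{-1/2},\qquad\cJ_*=c_3\,\e^3L_0^{-3(m-1)},
\]
with a small constant $c_3$ fixed below. For every $\psi$ satisfying \eqref{eq:psi} we have $\bar L\asymp L$ and $\bar a\asymp a$. Let $\mathcal C$ be the set of all tuples $(g,z,\psi,\check\vp,\check y,(Z_j))$ of the following kind.
\begin{itemize}
\item $g$ satisfies \eqref{eq:g}. On inner arms it is defined up to the largest possible length. Moreover $|z_j-1|\le c_1$.
\item $\psi$ is a function on the wires with the lengths corresponding to $z_j=1$. It satisfies \eqref{eq:psi} with $C=1$.
\item For each wire, $\check\vp$ is a function on $\R\times S^1$ with $\check\vp^0=0$ and $\|\check\vp\|\le1$.
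\item For each wire, $\check y$ is a function on $\R$ with $\|\check y\|+\|\de_\tau^2\check y\|\le\bar a$ and $\|P\check y\|\le\bar L^{4/3}\bar a^{3/2}$.
\item For each closed wire, $Z_j\in\mathbb C$ and $|Z_j|^2\le\cJ_*/4$.
\end{itemize}
We use the weak-$*$ topology for $g$, and locally uniform convergence for the other functions. Then $\mathcal C$ is convex, compact and metrizable.

Each element of $\mathcal C$ determines a surface. The wires are built from $(g,z)$. We transfer $\psi$ to them by a fixed smooth family of diffeomorphisms, which are the identity for $s\le2$ and on outer arms. On open wires we put $y=\check y$ and $\vp^\perp=\delta\check\vp$. On a closed wire we first make $\check y$ and $\check\vp$ periodic. For this, let $\varpi_0$ be a smooth step function, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. We multiply by
\[
\varpi(\tau)=\varpi_0(\tau/l)-\varpi_0((\tau-\cT)/l)
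\]
and sum over all periods. This operation leaves periodic functions unchanged, and it does not change any function on $[l,\cT-l]$. It adds $O(a/l)=O(L^{7/6}a^{3/2})$ to $\|Py\|$. Finally we put $\vp^0=y+\cG_0Py$. By Lemma \ref{lem:linear}(i), the surface is admissible.

\subsection{The fixed point map}
We define a map $\mathcal C\to\mathcal C$ and mark its values by $\sharp$.

\emph{The radius.} Let $\Xi:\R\to[-1,1]$ be smooth, with $\Xi'$ compactly supported and $\Xi=\log$ on $[\frac12,2]$. Put
\[
\psi^\sharp=\Xi\big(U/(N\vr)\big),
\]
transferred back to the fixed wires. By Lemma \ref{lem:U}(iii), $|(\psi^\sharp)'|\le C/\ell$ and $|(\psi^\sharp)''|\le CL^{2/5}\ell^{-2}$. By Lemma \ref{lem:U}(i), $\psi^\sharp$ differs by at most $CL^{-1}\log L$ between neighbours. So $\psi^\sharp$ satisfies the required bounds.

\emph{The curvature and the modes with zero mean.} Let $\kappa_*=\rho\sF/(2\int B_\Lambda)$, and put
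\begin{equation}\label{eq:perpmap}
(\vp^\sharp,\kappa^\sharp)=(0,\kappa_*)-\cG_\perp\Big(\cR^\perp+\big(\tfrac12\rho\sF-\cB\kappa_*\big)\cdot\hat\xi\Big).
\end{equation}
We have $\frac12\rho\sF-\cB\kappa_*=\int B_\Lambda(t)(\kappa_*(\tau)-\kappa_*(\tau+t))\,dt$. By \eqref{eq:Fbounds} and Proposition \ref{prop:expansion}, the argument of $\cG_\perp$ has norm $O(\delta L^{-3/2})$. Hence
\[
\|\vp^\sharp\|+|\kappa^\sharp-\kappa_*|\le C\delta L^{-3/2}\log L .
\]
Since $2\int B_\Lambda=L+O(\log L)$ and $|\sF|\le CL^{1/2}/\ell$, the function $k^\sharp=\kappa^\sharp/\rho$ satisfies \eqref{eq:ksharp}. We put $\check\vp^\sharp=\vp^\sharp/\delta$. We define $g^\sharp$ as in Lemma \ref{lem:g}, in the frames of the arms, and extend it by zero beyond the actual length of an inner arm. Both satisfy the required bounds.

\emph{The ripple.} Put $f=Py-\cL\vp^0-\cR^0$. By Proposition \ref{prop:expansion} and Lemma \ref{lem:linear}(i),
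\begin{equation}\label{eq:f}
\cE^0=\frac U\rho-N+Py-f,\qquad\|f\|\le CLa^{3/2}.
\end{equation}
Let $\hat y$ solve $P\hat y=f$ on $\R$. In terms of $A=\lambda_*\hat y-i\de_\tau\hat y$, this equation is
\begin{equation}\label{eq:A}
\dot A=i\lambda_*A-if/c_* .
\end{equation}
We prescribe $A(0)=0$ on open wires and $A(0)=\rho(0)^{-3/2}Z_j$ on closed ones. Let $\hat\cJ=\rho^3|A|^2$. By \eqref{eq:rho3a2} and \eqref{eq:A},
\begin{equation}\label{eq:Jdot}
|\de_\tau\hat\cJ|\le CLa^{1/2}\cJ_*\qquad\text{wherever }\hat\cJ\le4\cJ_* .
\end{equation}
We put
\[
\check y^\sharp=\zeta\hat y,\qquad\zeta=\eta*\chi(\hat\cJ/\cJ_*).
\]
Near the support of $\zeta$ we have $\hat\cJ\le3\cJ_*$. So the first bound on $\check y^\sharp$ holds if $c_3$ is small. By \eqref{eq:Jdot}, the derivatives of $\zeta$ are $O(La^{1/2})$. Hence $\|P\check y^\sharp\|\le CLa^{3/2}$, which gives the second bound.

\emph{The closed wires.} Let $Z_j^\sharp$ be the point of the disk $|Z|^2\le\cJ_*/4$ nearest to $\rho(0)^{3/2}A(\cT)$. Put
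\[
\Theta_j=\int_0^{\cT}\Big(\lambda_*-\frac{f\,\mathrm{Re}A}{c_*\max(|A|^2,\cJ_*/(8\rho^3))}\Big)d\tau=(1+o(1))\lambda_*\cT .
\]
If $\hat\cJ\ge\cJ_*/8$ on $[0,\cT]$, then $\Theta_j$ is the total change of the argument of $A$. Let $\Theta_j^*$ be an odd multiple of $\pi$ nearest to $\lambda_*|\cP_j|/\e$, where $|\cP_j|$ is the length of $\cP_j$. Let $z_j^\sharp$ be the point of $[1-c_1,1+c_1]$ nearest to $z_j-\Theta_j+\Theta_j^*$.

This map is continuous for each fixed $\e$. Indeed, along a convergent sequence in $\mathcal C$ the frames converge locally uniformly, and the surfaces converge locally in $C^{1,\alpha'}$ for $\alpha'<\alpha$. The tails of all integrals are uniformly small. So $U$, $\sF$, $\cB\kappa$, $\cE$ and $\cR$ converge locally uniformly. The operator $\cG_0$ and the terms of the uniformly convergent series defining $\cG_\perp$ have finite range, and their kernels depend continuously on the data. Thus all values of the map converge. By the Schauder--Tychonoff theorem, there is a fixed point.

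\subsection{Proof of Theorem \ref{theo2}}
We consider a fixed point and show that none of the truncations is active.

\emph{Step 1: $U=\rho N$.} We move from $s=1$ towards smaller $s$ in each junction, down to $s=dL_0^{1/2}$, and towards larger $s$ on the outer arms. As long as $\bar U(s)/(\vr L)\in[\frac23,\frac32]$, Lemma \ref{lem:U}(i) shows that $U/(N\vr)\in[\frac12,2]$. Then $\rho=U/N$ on all arms involved. By \eqref{eq:Ubar},
\[
\frac{d\log\bar U}{d\log s}=\frac{n}{\log(s/\e)}+O\Big(\frac{\log L}{L^2}\Big),
\]
with $n=2$ for $s<1$ and $n=m$ for $s>1$. Integration gives $\bar U=(1+o(1))\vr L$, so the condition never fails. Therefore
\begin{equation}\label{eq:step1}
U=\rho N\quad\text{and}\quad\rho=(1+o(1))\vr\qquad\text{on all of }\Gamma .
\end{equation}
The same differential equation gives $\bar U(s)=(c+o(1))(\log s)^m$ as $s\to\infty$, with some $c=c(\e)>0$.

\emph{Step 2: $\Theta_j=\Theta_j^*$.} By \eqref{eq:step1}, the period of the $j$-th closed wire is $\cT=(1+o(1))z_j|\cP_j|/\e$. So $\Theta_j>\Theta_j^*$ if $z_j=1+c_1$, and $\Theta_j<\Theta_j^*$ if $z_j=1-c_1$. Both cases contradict $z_j^\sharp=z_j$. Hence $z_j$ is an interior point, $\Theta_j=\Theta_j^*$, and $z_j=1+o(1)$.

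\emph{Step 3: $\cE=0$.} At the fixed point $\vp^\perp=\vp^\sharp$ and $\kappa=\kappa^\sharp$. So \eqref{eq:expansion}, \eqref{eq:perpmap} and Lemma \ref{lem:linear}(ii) give $\cE^\perp=0$. By \eqref{eq:f} and \eqref{eq:step1}, $\cE^0=P(y-\hat y)$. Thus $\cE=0$ and $\cJ=\hat\cJ$ on every open interval where $y=\hat y$. By \eqref{eq:Jdot}, $\hat\cJ$ changes by $o(\cJ_*)$ over an interval of length $10\,l$, provided it starts below $\cJ_*$. Note also that $l\gg a^{-1/3}$.

On an open wire $\hat\cJ(0)=0$. Suppose that $\tau_2>0$ is the first point with $\hat\cJ=\cJ_*/2$. Then $\zeta=1$, and so $y=\hat y$, on $[-l,\tau_2+l]$. Proposition \ref{prop:adiabatic} gives $\hat\cJ(\tau_2)=o(\cJ_*)$, a contradiction. The same argument applies for negative $\tau$. Hence $\zeta\equiv1$ and $\cE\equiv0$.

On a closed wire $\hat\cJ(0)\le\cJ_*/4$. We apply the same argument with $\tau_1=2l$ and $\tau_2\le\cT-2l$, and use \eqref{eq:Jdot} on the remaining intervals. This gives
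\[
\hat\cJ=\hat\cJ(0)+o(\cJ_*)\qquad\text{on }[0,\cT].
\]
Suppose that $A(\cT)\ne A(0)$. Since $Z_j^\sharp=Z_j$, it follows that $\hat\cJ(0)=\cJ_*/4$ and that $A(\cT)$ is a positive multiple of $A(0)$. Then $\hat\cJ\ge\cJ_*/8$ on $[0,\cT]$, and so $\Theta_j\in2\pi\mathbb Z$. This contradicts Step 2. Hence $A(\cT)=A(0)$. As $f$ is periodic, so is $\hat y$. Therefore $\zeta\equiv1$, $y=\hat y$ and $\cE\equiv0$.

\emph{Step 4: conclusion.} We have shown that $u=0$ on $\Sigma$. Let $\tilde u=|u|$ inside the tubes and $\tilde u=\max(-u,0)$ in $\Omega$. This function is subharmonic on $\R^3$. By Lemma \ref{lem:U}(ii) and Step 1, it grows at most like a power of $\log|x|$, and for large $|x|$ it vanishes unless $\dist(x,\Gamma)\le|x|/L$. The mean value inequality then gives $\sup_{B_R}\tilde u\le\frac14\sup_{B_{2R}}\tilde u$ for all large $R$. This forces $\tilde u\equiv0$.

So $u$ vanishes inside the tubes, which is the equilibrium property. The set $\Omega$ is connected, and $u>0$ in $\Omega$ by the strong maximum principle. The jump relation gives $\nabla u=\nu$ on $\Sigma$. Thus $u$ solves \eqref{eq:main} in a $C^{1,\alpha}$ domain, and such a free boundary is real analytic \cite{AC,KN}.

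The growth of $u$ follows from Lemma \ref{lem:U}(ii) and Step 1. The statements on the topology and on the limit $\e\to0$ follow from Lemma \ref{lem:geometry}, the construction of the wires, and $z_j=1+o(1)$. \qed

\subsection{Proof of Theorem \ref{theo1}}
Inscribe in $\cK$ a polygonal link with at least $m_0$ edges and at least eight edges in each component. If it is fine enough, it lies in $\mathcal U$, is isotopic to $\cK$, and has exterior angles less than $\pi/2$. After a small perturbation of the vertices, (P1) and (P2) hold.

The infinitesimal rotation about the line through $p$ and $p'$ corresponds, linearly and up to a factor, to $(1,p)\wedge(1,p')\in\bigwedge^2\R^4$. So (P3) holds off a real algebraic set of vertex positions. This set is proper, because the six edges of a tetrahedron span $\bigwedge^2\R^4$ and can be covered by a path of seven steps. Hence (P3) also holds after a small perturbation. Theorem \ref{theo2} with small $\e$ now gives the result. \qed

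\appendix
\section{Identities involving modified Bessel functions}

Let $I_j$ and $K_j$ be the modified Bessel functions. We use the following standard facts, valid for $\lambda>0$ and $j\ge0$ with $K_{-1}=K_1$:
\[
\lambda(I_j'K_j-I_jK_j')=1,\qquad-\lambda K_j'=\lambda K_{j-1}+jK_j,\qquad0<K_0<K_1,
\]
and
\[
\frac1{4\pi}\iint\frac{e^{i(\lambda t+j\theta')}}{(t^2+2r^2(1-\cos\theta'))^{1/2}}\,dt\,d\theta'=I_j(\lambda r)K_j(\lambda r).
\]
Differentiating at $r=1$, we see that the kernel $(1-\cos\theta')/(4\pi D^3)$ has the multiplier $-\frac\lambda2(I_jK_j)'$. Its total mass is $\frac12$. The eigenvalues of $\cL$ without cutoff are therefore
\begin{equation}\label{eq:Vj}
V_j(\lambda)=\frac12-\frac\lambda2(I_jK_j)'-I_jK_j=I_j\,\big((j-1)K_j+\lambda K_{j-1}\big).
\end{equation}
They are even in $j$ and in $\lambda$. For $j\ge1$ they are positive when $\lambda\ne0$, and $V_j(0)=(j-1)/(2j)$. By the asymptotic expansions of $I_0$, $K_0$ and $K_1$, the function $V_0-\frac12$ is a symbol of order $-1$ at infinity.

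The factor $\lambda K_1-K_0$ of $V_0$ is the one found in \cite{FMW}. The quotient $\lambda K_1/K_0$ increases from $0$ to $\infty$, with derivative $\lambda(K_1^2-K_0^2)/K_0^2>0$. So $V_0$ has exactly one positive zero $\lambda_*$, and this zero is simple. We put $c_*=-V_0'(\lambda_*)/(2\lambda_*)$. Then $1/V_0-1/(c_*(\lambda_*^2-\lambda^2))$ is smooth near $\pm\lambda_*$.

Finally, $\mathsf k(r)=K_0(\lambda_*r)/K_0(\lambda_*)$ satisfies $(r\mathsf k')'=\lambda_*^2r\mathsf k$, with $\mathsf k(1)=1$ and $\mathsf k'(1)=-1$. Multiplying by $\mathsf k$ and integrating gives
\begin{equation}\label{eq:alpha}
\int_1^\infty\mathsf k'^2\,r\,dr+\lambda_*^2\int_1^\infty\mathsf k^2\,r\,dr=1 .
\end{equation}

\end{document}
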